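\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{Theorem}\textbf{\theTheorem.}\ }

\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\D}{\mathbf D}
\newcommand{\bL}{\mathbb L}
\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bk}{\mathbf k}
\newcommand{\eps}{\epsilon}
\newcommand{\Mbar}{\overline M}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
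\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}

\title{When is a self-intersection a fibration\\ in arbitrary characteristic?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the derived self-intersection of a closed embedding of
schemes is a linear fibration, with no assumption on the characteristic or
on the singularities. Besides the class found by Arinkin and
C\u ald\u araru there is one obstruction for each power of a non-invertible
prime. For a local complete intersection only the powers smaller than the
codimension count, and toric examples show that each of them is needed. We
also construct, for each power $q$ of the characteristic $p$, a smooth
projective variety of dimension $q+1$ whose HKR spectral sequence has
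$d_q\neq0$. In particular the HKR decomposition first fails in dimension
$p+1$.
\end{abstract}

\section*{Introduction}

\para
Let $i:X\hookrightarrow Y$ be a closed embedding of schemes, with cotangent
complex $\bL$. Its derived self-intersection $W=X\times^R_YX$ has structure
complex $\cO_W=i^*i_*\cO_X$. We say that $W$ \emph{fibers over} $X$ if
$\cO_W$ is isomorphic, as a derived (simplicial commutative)
$\cO_X$-algebra, to the derived symmetric algebra $\bS(F)$ of a complex $F$
concentrated in negative degrees. This paper is about the following problem.
\begin{quote}
\emph{If nothing is assumed about $X$, $Y$, or the characteristic, what are
the obstructions to fibering $W$ over $X$?}
\end{quote}

\para
Arinkin and C\u ald\u araru \cite{AC} treated the case where $X$ is a local
complete intersection (lci) of codimension $c$ in a smooth variety $Y$, over
a field of characteristic zero or greater than $c$. They proved that $W$
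fibers over $X$ exactly when the normal bundle $N$ extends to the first
infinitesimal neighborhood of $X$. The obstruction to extending $N$ is a
relative Atiyah class, so their condition can be stated for any embedding:
\begin{center}
\begin{tabular}{cl}
$(*)$ & The Atiyah class $\alpha_\bL:\bL\to\bL\otimes\bL[1]$ of $\bL$
relative to $Y$ is zero.
\end{tabular}
\end{center}
For later developments in characteristic zero see \cite{ACH,CCT,Gri}.

\para
In small characteristic attention has centered on the diagonal of a smooth
variety $X$, which always satisfies $(*)$. Here the problem is whether the
Hochschild--Kostant--Rosenberg (HKR) isomorphism
$\Delta^*\Delta_*\cO_X\cong\bigoplus_b\Omega_X^b[b]$ exists. If it does,
the HKR spectral sequence
\[ E_2^{a,-b}=H^a(X,\Omega^b_X)\Rightarrow \HH_{b-a}(X) \]
degenerates. In characteristic $p$ the isomorphism was obtained by Yekutieli
\cite{Yek} for $\dim X<p$, and by Antieau and Vezzosi \cite{AV} for smoothly
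compactifiable $X$ of dimension $p$. Antieau, Bhatt and Mathew \cite{ABM}
found a smooth projective variety of dimension $2p$ with $d_p\ne0$, so $(*)$
is not sufficient in general. Mundinger \cite{Mun} showed that $d_r=0$ for
$r<p$, and computed $d_p$ for varieties that lift modulo $p^2$.

\para\label{par:conditions}
To state our criterion, filter $\cO_W$ by the derived powers $J^n$ of the
ideal of the diagonal $X\to W$. The graded pieces are the symmetric powers
$\bS^n\bL$, and we have connecting morphisms
\[ \eps_n:\cO_W/J^n\longrightarrow \bS^n\bL[1]. \]
We write $(*_n)$ for the condition $\eps_n=0$. It involves no choices. If
$i$ is lci with conormal bundle $E=N^\vee$, it takes the following form:
\begin{center}
\begin{tabular}{cl}
$(*_n)$ & The identity of $\wedge^nE$, regarded as a section of
$\mathcal{E}xt^n_Y(\cO_X,\wedge^nE)$,\\
& comes from a global class in $\Ext^n_Y(\cO_X,\wedge^nE)$.
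\end{tabular}
\end{center}
Call an integer $q>1$ \emph{critical} for $X$ if it is a power of a prime
which is not invertible on $X$. Our main result says that only the critical
degrees carry new obstructions.

\begin{Theorem}\label{thm:main}
Let $i:X\hookrightarrow Y$ be any closed embedding of schemes. Then $W$
fibers over $X$ if and only if $(*)$ holds and $(*_q)$ holds for every
critical $q$. When this happens, $\cO_W\cong\bS(\bL)$.

If $i$ is lci of codimension $c$, then $W$ fibers over $X$ if and only if
$(*)$ holds and $(*_q)$ holds for every critical $q<c$. When this happens,
$\cO_W\cong\bS(E[1])=\bigoplus_j\wedge^jE[j]$.
\end{Theorem}

\begin{Corollary}\label{cor:main}
Let $i$ be lci of codimension $c\ge2$.
\begin{itemize}
\item[a)] If $(c-1)!$ is invertible on $X$, for instance in characteristic
$p\geq c$, then $W$ fibers over $X$ if and only if $(*)$ holds.
\item[b)] In characteristic $p$, let $q\ge1$ be the largest power of $p$
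smaller than $c$. Whether $W$ fibers over $X$ depends only on the embedding
of $X$ in its $q$-th infinitesimal neighborhood.
\item[c)] If $(*)$ holds and $(*_q)$ holds for all critical $q<c$, then
\[ \Ext^n_Y(\cO_X,\cO_X)\cong\bigoplus_{a+b=n}H^a(X,\wedge^bN). \]
\end{itemize}
\end{Corollary}

\noindent
No condition $(*_q)$ can be omitted from the theorem, and the bounds in a)
and b) cannot be improved. This is already seen on toric varieties.

\begin{Theorem}\label{thm:toric}
Let $q>1$ be a power of $p$, and let $T$ be the projective bundle
$\bP(\cO\oplus\cO(q))$ over $\bP^q$, over a field of characteristic $p$. The
diagonal of $T$, which has codimension $q+1$, satisfies $(*)$ and $(*_n)$
for all $n\neq q$, but not $(*_q)$. There is a second embedding of $T$ in a
smooth projective variety which has the same $(q-1)$-st infinitesimal
neighborhood as the diagonal, and whose self-intersection fibers over $T$.
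\end{Theorem}

\noindent
With a different construction the same obstruction becomes visible in the
cohomology of a projective variety, without any increase in dimension.

\begin{Theorem}\label{thm:ss}
Let $q>1$ be a power of $p$. Over any algebraically closed field of
characteristic $p$ there is a smooth projective variety of dimension $q+1$
whose HKR spectral sequence has $d_q\neq0$. For smooth varieties of
dimension at most $q$ one always has $d_q=0$.
\end{Theorem}

\noindent
For $q=p$ this lowers the dimension $2p$ of \cite{ABM} to $p+1$, which is
the minimum allowed by \cite{AV}.

\para
Several of the ideas we use have appeared elsewhere. In characteristic zero
there are no critical integers, and Theorem~\ref{thm:main} is then the
counterpart for schemes of a known principle: the Atiyah class is the only
obstruction to a formal exponential map. See \cite{Yu} for complex manifolds
and \cite{SSX} for dg manifolds. The prime powers enter through the greatest
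common divisor of the binomial coefficients, as they do in Lazard's theory
of formal group laws \cite{Laz}. Gaining one degree by duality is an idea of
Deligne and Illusie \cite{DI}, which was applied to the diagonal in
\cite{AV}; our form of it needs no properness. The examples rest on the
observation of \cite{ABM}, made for $B\mu_p$, that the $p$-th power of the
Chern class of a $p$-torsion line bundle cannot survive in the HKR spectral
sequence. What we add is a supply of varieties of the smallest possible
dimension on which such powers are non-zero.

The parallel with the Deligne--Illusie theorem which was pointed out in
\cite{AC} thus extends to the numerical bounds. There a first-order lifting
suffices in dimension at most $p$, and Petrov \cite{Pet} showed that it does
not suffice in dimension $p+1$. Non-zero differentials on arbitrarily late
pages of the Hodge-to-de Rham spectral sequence were recently found by Cheng
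\cite{Che}.

\para
The paper has three sections. Section~1 shows that the conditions of
Theorem~\ref{thm:main} are sufficient. Section~2 shows that they are
necessary, and identifies the infinitesimal neighborhood on which each of
them depends. Section~3 contains the examples.

Throughout, $\D(X)$ is the derived category of $\cO_X$-modules, and functors
between derived categories are derived. The ideal of $X$ is $\cI$, and
$X^{(n)}\subset Y$ is cut out by $\cI^{n+1}$. By lci of codimension $c$ we
mean that $\cI$ is locally generated by a regular sequence of length $c$.
There is no ground field until Section~3.

\section{The direct implication}

This section proves that the conditions of Theorem~\ref{thm:main} make $W$ a
fibration. We split the filtration of $\cO_W$ one step at a time. Splittings
in degrees $a$ and $b$ can be multiplied, and their product splits degree
$a+b$ up to the factor $\binom{a+b}{a}$.

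\para\label{par:setup}
We use the simplicial framework of \cite[Chapters I and II]{Ill}. Put
$R=i^{-1}\cO_Y$ and let $P\to\cO_X$ be the standard simplicial resolution by
$R$-algebras. The stalks of its terms are polynomial algebras over the
stalks of $R$. The derived category of simplicial $P$-modules is equivalent
to $\D^{\le0}(X)$. Any morphism in it is represented by an actual map, once
its source is replaced by a suitable termwise flat module. Tensor products
and symmetric powers of termwise flat modules, formed termwise, compute the
derived functors. We make such replacements without further comment.

The ring $B=P\otimes_RP$ has a left and a right $P$-algebra structure. With
the left one it represents $\cO_W$. Let $J$ be the kernel of the
multiplication $B\to P$, and set
\[ \cP^n=B/J^{n+1},\qquad S^n=J^n/J^{n+1}=\Sym_P^n(J/J^2). \]
These modules are termwise flat on either side, and $S^n$ represents
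$\bS^n\bL$. Since $i$ is a closed embedding we have $H^0(J)=0$. Quillen's
convergence theorem \cite[Theorem 6.12]{Qui}, applied on stalks, then says
that
\begin{equation}\label{eq:quillen}
J^n\in\D^{\le-n}(X)\quad\text{for all }n.
\end{equation}

\para
For a $P$-module $V$ let $\cP^n(V)=\cP^n\otimes_PV$ be its module of
principal parts. The tensor product uses the right structure of $\cP^n$, and
the result is a $P$-module through the left structure. The functor
$\cP^n(-)$ is exact and preserves quasi-isomorphisms. For $n\ge1$ the
sequence
\begin{equation}\label{eq:jets}
0\to S^n\otimes V\to\cP^n(V)\to\cP^{n-1}(V)\to0
\end{equation}
defines a morphism
\[ \eps_n(V):\cP^{n-1}(V)\to S^n\otimes V[1]. \]
By definition $\eps_1(V)$ is the relative Atiyah class $\alpha_V$, and
$\eps_n=\eps_n(\cO_X)$. The unit gives a decomposition
$\cP^n=P\oplus J/J^{n+1}$, so $\eps_1=0$.

\para\label{par:lci}
Suppose for a moment that $i$ is lci. Then $\bL=E[1]$, and
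$S^n=\wedge^nE[n]$ by d\'ecalage \cite[I.4.3.2]{Ill}. Together with
\eqref{eq:quillen} this gives, for a vector bundle $V$,
\[ \cP^n(V)=\tau^{\ge-n}i^*i_*V. \]
Hence $\eps_n(V)=0$ if and only if some morphism
$i^*i_*V\to\wedge^nE\otimes V[n]$ induces the identity on $H^{-n}$. For
$V=\cO_X$, adjunction turns this into the form of $(*_n)$ given in
(\ref{par:conditions}). For $n=1$, adjunction turns it into the existence of
an extension of $i_*V$ by $i_*(E\otimes V)$ on which $\cI$ acts through the
identity of $E\otimes V$. Such an extension is the same as a vector bundle
on $X^{(1)}$ extending $V$. Therefore our condition $(*)$ agrees with that
of \cite{AC}.

We go back to an arbitrary closed embedding.

\begin{Lemma}\label{lem:section}
\begin{itemize}
\item[a)] For $n\geq 1$, the classes $\eps_1,\dots,\eps_n$ all vanish if and
only if the projection $J/J^{n+1}\to\bL$ has a section in $\D(X)$.
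\item[b)] If $\eps_n=0$ for all $n$, then $\cO_W\cong\bS(\bL)$ as derived
$\cO_X$-algebras.
\end{itemize}
\end{Lemma}

\begin{proof}
The class $\eps_k$ vanishes exactly when $J/J^{k+1}\to J/J^k$ has a section.
Composing such sections gives one direction of a). Conversely, a section
$\bL\to J/J^{n+1}$ extends to a map of filtered algebras
$\bS(\bL)/\bS^{>n}(\bL)\to\cP^n$, which is a quasi-isomorphism on graded
pieces. So $\cP^k\to\cP^{k-1}$ has a section for each $k\le n$.

In b) we obtain compatible sections $\bL\to J/J^{n+1}$ for all $n$. The
complexes involved have quasi-coherent cohomology, so taking sections over
affine open sets and using \eqref{eq:quillen} shows that
$J\cong R\varprojlim J/J^{n+1}$. Thus $J\to\bL$ has a section. The resulting
algebra map $\bS(\bL)\to B$ is a quasi-isomorphism modulo the $n$-th step of
the filtration, for every $n$. On both sides that step lies in
$\D^{\le -n}(X)$, so the map is a quasi-isomorphism.
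\end{proof}

\para
An \emph{$a$-connection} on $V$ is a section of $\cP^a(V)\to V$ in $\D(X)$.
It induces connections of all smaller orders. Condition $(*)$ says that
$\bL$ has a $1$-connection.

We shall also need Grothendieck's comultiplication on principal parts
\cite[16.8.9]{EGA}. The ring map $B\to B\otimes_PB$ given by
$x\otimes y\mapsto(x\otimes1)\otimes(1\otimes y)$ is linear for both outer
$P$-module structures. It sends a generator $\xi=1\otimes x-x\otimes1$ of
$J$ to $\xi\otimes1+1\otimes\xi$, and therefore induces maps
\[ \delta:\cP^{a+b}(V)\to\cP^a(\cP^b(V)). \]
When the image of a product of $a+b$ generators is expanded, the only
surviving terms have $a$ factors on the left and $b$ on the right. So
$\delta$ maps $S^{a+b}\otimes V$ into $S^a\otimes S^b\otimes V$, by the
formula
\begin{equation}\label{eq:delta}
\xi_1\cdots\xi_{a+b}\otimes v\longmapsto
\sum_{|\Sigma|=a}\ \prod_{j\in\Sigma}\xi_j\otimes
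\prod_{j\notin\Sigma}\xi_j\otimes v .
\end{equation}

\begin{Lemma}\label{lem:conn}
\begin{itemize}
\item[a)] The property of having an $a$-connection is preserved by shifts,
tensor products, the functors $\bS^b$, and inverses of line bundles.
\item[b)] If $V$ has an $a$-connection and $\eps_a=0$, then $\eps_a(V)=0$.
\item[c)] If $\eps_k=0$ for all $k\le a+1$, then $\bL$ has an
$a$-connection.
\end{itemize}
\end{Lemma}

\begin{proof}
An $a$-connection extends to a $\cP^a$-linear map
\[ V\otimes_P\cP^a\longrightarrow\cP^a\otimes_PV \]
between the extensions of scalars of $V$ along the two maps $P\to\cP^a$. On
the graded pieces of the $J$-adic filtration it induces the identity of
$S^k\otimes V$, so it is a filtered quasi-isomorphism. Conversely, an
isomorphism between these two $\cP^a$-modules which reduces to the identity
of $V$ restricts to an $a$-connection. The operations in a) commute with
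extension of scalars, which proves a). The filtered quasi-isomorphism
identifies $\eps_a(V)$ with $\id_V\otimes\eps_a$, which proves b).

For c), take the section $\sigma:\bL\to J/J^{a+2}$ provided by
Lemma~\ref{lem:section}, and let $r:\cP^1=P\oplus\bL\to\bL$ be the
projection. Consider
\[ \bL\xrightarrow{\ \sigma\ }\cP^{a+1}\xrightarrow{\ \delta\ }
\cP^a(\cP^1)\xrightarrow{\cP^a(r)}\cP^a(\bL). \]
Its composition with $\cP^a(\bL)\to\bL$ is
$\bL\to\cP^{a+1}\to\cP^1\to\bL$, which is the identity.
\end{proof}

\noindent
The next statement is the multiplication of splittings announced above.

\begin{Proposition}\label{prop:binom}
Let $a,b\ge1$. If $\eps_b(V)=0$ and $\eps_a(S^b\otimes V)=0$, then
\[ \binom{a+b}{a}\,\eps_{a+b}(V)=0. \]
\end{Proposition}

\begin{proof}
The hypotheses provide retractions in $\D(X)$
\[ r:\cP^b(V)\to S^b\otimes V,\qquad
r':\cP^a(S^b\otimes V)\to S^a\otimes S^b\otimes V \]
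of the inclusions in \eqref{eq:jets}. Let $\rho$ be the composition
\[ \cP^{a+b}(V)\xrightarrow{\delta}\cP^a(\cP^b(V))
\xrightarrow{\cP^a(r)}\cP^a(S^b\otimes V)\xrightarrow{r'}
S^a\otimes S^b\otimes V\longrightarrow S^{a+b}\otimes V, \]
where the last map is multiplication. Let $\iota$ be the inclusion of
$S^{a+b}\otimes V$ in $\cP^{a+b}(V)$. The map $\delta\iota$ factors through
the submodule $S^a\otimes S^b\otimes V$, and on this submodule
$r'\circ\cP^a(r)$ is the identity. So $\rho\iota$ is \eqref{eq:delta}
followed by multiplication, that is, $\rho\iota=\binom{a+b}{a}\id$. The
claim follows because $\iota[1]\circ\eps_{a+b}(V)=0$.
\end{proof}

\begin{Proposition}\label{prop:step}
Let $n\ge2$. Assume that $(*)$ holds and that $\eps_k=0$ for all $k<n$. If
$n$ is a power of a prime $p$, then $p\,\eps_n=0$. Otherwise $\eps_n=0$.
\end{Proposition}

\begin{proof}
For $n=2$ apply Proposition~\ref{prop:binom} with $a=b=1$ and $V=\cO_X$. Its
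hypotheses are $\eps_1=0$ and $(*)$.

Let $n\ge3$ and $1\le a\le n-2$. By Lemma~\ref{lem:conn} the complex $\bL$
has an $a$-connection, hence so does $S^{n-a}$, and hence
$\eps_a(S^{n-a})=0$. Also $\eps_{n-a}=0$. Proposition~\ref{prop:binom} gives
$\binom na\eps_n=0$. Since $\binom n{n-1}=\binom n1$, this holds for all
$0<a<n$. The greatest common divisor of these binomial coefficients is $p$
if $n$ is a power of the prime $p$, and is $1$ otherwise.
\end{proof}

\para\label{par:duality}
For lci embeddings duality disposes of one more degree. Let $i$ be lci of
codimension $c\geq 1$ and put $\lambda=\wedge^cN$. The complex $i_*\cO_X$ is
perfect, with dual $i_*\lambda[-c]$. Pulling back to $X$ we get
\[ \cP^c(\lambda)=i^*i_*\lambda\cong\cO_W^\vee[c]. \]
Both $\cO_W$ and $\cP^c(\lambda)$ have locally free cohomology sheaves in
degrees $-c,\dots,0$, and the duality exchanges degrees $0$ and $-c$. The
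projection $\cO_W\to\cO_X$ has a section, so dually $\eps_c(\lambda)=0$.

Suppose now that for some integer $m$ the map $m\cdot\id_\lambda$ lifts to a
morphism $\lambda\to\cP^{c-1}(\lambda)$. As $\eps_c(\lambda)=0$, it lifts
further to $\cP^c(\lambda)$. The dual of this lift is a morphism
$\cO_W\to\wedge^cE[c]$ which induces multiplication by $m$ on $H^{-c}$.
Therefore
\begin{equation}\label{eq:dual}
m\cdot\id_\lambda\text{ lifts to }\cP^{c-1}(\lambda)
\quad\Longrightarrow\quad m\,\eps_c=0.
\end{equation}

\begin{Proposition}\label{prop:top}
Let $i$ be lci of codimension $c\ge2$. If $(*)$ holds and $\eps_k=0$ for all
$k<c$, then $\eps_c=0$.
\end{Proposition}

\begin{proof}
Since $\lambda^{-1}[c]=\bS^c\bL$, Lemma~\ref{lem:conn} shows that $\lambda$
has an $a$-connection whenever $\bL$ has one. For $c=2$, condition $(*)$
thus allows us to take $m=1$ in \eqref{eq:dual}.

Let $c\ge3$. By Lemma~\ref{lem:conn} the bundle $\lambda$ has a
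$(c-2)$-connection $\sigma$, and both $\eps_{c-2}(\lambda)$ and
$\eps_1(S^{c-2}\otimes\lambda)$ vanish. Proposition~\ref{prop:binom} with
$a=1$, $b=c-2$ yields $(c-1)\eps_{c-1}(\lambda)=0$. So $(c-1)\sigma$ lifts to
$\cP^{c-1}(\lambda)$, and $(c-1)\eps_c=0$ by \eqref{eq:dual}. On the other
hand $c\,\eps_c=0$ by Proposition~\ref{prop:step}. Subtracting gives
$\eps_c=0$.
\end{proof}

\para
We can now prove that the conditions in Theorem~\ref{thm:main} are
sufficient. By Lemma~\ref{lem:section} it is enough to show that $\eps_n=0$
for all $n$. We know this for $n=1$, and we argue by induction. If $n$ is
not critical, Proposition~\ref{prop:step} shows that $\eps_n$ is killed by
an integer invertible on $X$, so it vanishes. If $n$ is critical, then
$\eps_n=0$ is one of the hypotheses. In the lci case this hypothesis is
needed only for $n<c$: the case $n=c$ is Proposition~\ref{prop:top}, and
$S^n=0$ for $n>c$. \qed

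\para
The argument also allows coefficients. Suppose that $i$ is lci and satisfies
the conditions of Theorem~\ref{thm:main}, and let $V$ be a vector bundle on
$X$. \emph{Then $i^*i_*V$ is formal if and only if $V$ extends to $X^{(1)}$
and $\eps_q(V)=0$ for all critical $q$.} Indeed, by (\ref{par:lci})
formality means that all the $\eps_n(V)$ vanish. If they vanish in degrees
below $n$, where $n\geq 2$, then $V$ has an $(n-1)$-connection.
Lemma~\ref{lem:conn} and Proposition~\ref{prop:binom} then give
$\binom na\eps_n(V)=0$ for all $0<a<n$, and we conclude as before.

\section{The converse implication}

Here we finish the proofs of Theorem~\ref{thm:main} and
Corollary~\ref{cor:main}. We also show that inside a regular scheme only lci
subschemes can have a self-intersection which is a fibration.

\begin{Proposition}\label{prop:converse}
If $W$ fibers over $X$, then $(*)$ holds and $(*_n)$ holds for every $n$. If
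$i$ is lci, the same is true as soon as $\cO_W$ is isomorphic in $\D(X)$ to
the sum of its shifted cohomology sheaves.
\end{Proposition}

\begin{proof}
Let $\bS(F)\cong\cO_W$ with $F\in\D^{<0}(X)$. As $\Hom(F,\cO_X)=0$, the map
$F\to\cO_W$ factors through $J$, and the isomorphism respects the
augmentations. The cotangent complexes of the two algebras over $\cO_X$,
restricted along the augmentations, are $F$ and $J/J^2=\bL$. Hence
$F\to J\to\bL$ is an isomorphism, and $J\to\bL$ has a section. By
Lemma~\ref{lem:section} all the $\eps_n$ vanish.

In the lci case the $\eps_n$ are the connecting maps between the truncations
of $\cO_W$, so they vanish whenever $\cO_W$ is formal. In both cases
Lemma~\ref{lem:conn}\,c) with $a=1$ gives $(*)$.
\end{proof}

\noindent
This proves Theorem~\ref{thm:main}. It also shows that for lci embeddings it
does not matter whether formality is required of $\cO_W$ as a complex or as
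an algebra.

\para
Suppose that $Y$ is regular and that $W$ fibers over $X$. A standard
argument from Andr\'e--Quillen homology shows that $i$ must then be lci. For
$x\in X$ with residue field $\kappa$, the complex
\[ \bS(\bL\otimes\kappa)\cong\cO_W\otimes\kappa
=\kappa\otimes^L_{\cO_{Y,x}}\cO_{X,x} \]
is bounded. If $H^{-2}(\bL\otimes\kappa)$ were non-zero, then $\kappa[2]$
would be a summand of $\bL\otimes\kappa$. Then
$\bS^m(\kappa[2])\cong\kappa[2m]$ would be a summand of this bounded complex
for every $m$, which is impossible. So $H^{-2}(\bL\otimes\kappa)=0$, and
this vanishing means that $\cI_x$ is generated by a regular sequence
\cite[Th\'eor\`eme VI.25]{And}. The non-lci cases of Theorem~\ref{thm:main}
in which $W$ does fiber therefore all have $Y$ singular.

\begin{Proposition}\label{prop:nbhd}
Let $i$ be lci and $n\ge1$. Whether $(*_n)$ holds depends only on the
embedding $f:X\hookrightarrow X^{(n)}$.
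\end{Proposition}

\begin{proof}
We have $H^{-1}(f^*f_*\cO_X)=E$, and the product on Tor sheaves gives a map
$\mu:\wedge^nE\to H^{-n}(f^*f_*\cO_X)$ which depends only on $f$. The
natural morphism $i^*i_*\cO_X\to f^*f_*\cO_X$ is multiplicative, so it
induces $\mu$ on $H^{-n}$. We claim that $(*_n)$ holds if and only if there
is a morphism $\rho:f^*f_*\cO_X\to\wedge^nE[n]$ with
$H^{-n}(\rho)\circ\mu=\id$. By (\ref{par:lci}) and adjunction, this will
follow if we show that
\[ \Ext^n_{X^{(n)}}(\cO_X,G)\to\Ext^n_Y(\cO_X,G) \]
is surjective for every $\cO_X$-module $G$.

Represent a class in the target by a chain map $\phi:Q_\bullet\to G[n]$,
where $Q_\bullet$ is a resolution of $\cO_X$ by $\cO_Y$-modules with free
stalks. With the convention $\cI^m=\cO_Y$ for $m\le0$, define a subcomplex by
\[ Q'_j=\cI^{n+1-j}Q_j+d(\cI^{n-j}Q_{j+1}). \]
The map $\phi$ and the augmentation both vanish on $Q'$, and $Q/Q'$ is a
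complex of modules on $X^{(n)}$. So it suffices to check that
$Q/Q'\to\cO_X$ is a quasi-isomorphism.

The construction $Q\mapsto Q'$ is compatible with chain maps. It is also
compatible with homotopies, since a homotopy carries
$Q'_j\subset\cI^{n-j}Q_j$ into $\cI^{n-j}Q_{j+1}\subset Q'_{j+1}$. On stalks
we may therefore replace $Q$ by the Koszul complex $K$ of a regular sequence
generating $\cI$. Here $K'_j=\cI^{n+1-j}K_j$. The subcomplexes with terms
$\cI^{m-j}K_j$ filter $K/K'$, and the graded pieces are the Koszul complexes
\[ \wedge^mE\to\wedge^{m-1}E\otimes E\to\dots\to\Sym^mE,\qquad 0\le m\le n. \]
These are exact for $m>0$, and for $m=0$ we get $\cO_X$.
\end{proof}

\para
Corollary~\ref{cor:main} follows. If $(c-1)!$ is invertible there is no
critical integer below $c$, which gives a). Part b) combines
Theorem~\ref{thm:main} with Proposition~\ref{prop:nbhd} and the fact that
$(*)$ involves only $X^{(1)}$. Part c) comes from the adjunction
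$\Ext^n_Y(\cO_X,\cO_X)=\Hom(\cO_W,\cO_X[n])$. \qed

\section{The examples}

This section proves Theorems~\ref{thm:toric} and~\ref{thm:ss}. We work over
a field $\bk$ of characteristic $p$, and $q>1$ is a power of $p$. We first
relate the class $\eps_q$ of a diagonal to $q$-torsion line bundles, and
then construct suitable line bundles.

\para\label{par:diag}
Let $X$ be a smooth variety of dimension $d$, embedded diagonally in
$X\times X$. Any vector bundle $V$ on $X$ is the restriction of
$\mathrm{pr}_1^*V$, so $\Delta^*\Delta_*V\to V$ has a section. Hence $(*)$
holds, and $\eps_d=0$ by \eqref{eq:dual}. Both $\cO_X$ and $\Omega^d_X[d]$
are thus direct summands of $\cO_W$. In the HKR spectral sequence no
non-zero differential can leave $H^a(X,\cO_X)$ or reach $H^a(X,\Omega_X^d)$.

The differential $d_r$ goes from a subquotient of $H^a(X,\Omega^b_X)$ to a
subquotient of $H^{a+r}(X,\Omega_X^{b+r-1})$. If $d\le q$, then for degree
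reasons $d_q$ could be non-zero only when $d=q$, $a=0$ and $b\le1$. We have
just excluded both cases, so the last assertion of Theorem~\ref{thm:ss}
holds.

\para
Let $L=\cO_X(D)$ be a line bundle on $X$, and let $f$ be a rational function
with $\dv f=qD$. Locally $f$ is a unit times a $q$-th power. It therefore
defines a global section of $\cO_X^\times/\cO_X^{\times q}$, and the form
\[ \omega_L=df/f \]
is regular. If $X$ is projective, this form depends only on $L$, is additive
in $L$, and commutes with pullback. We denote the Hodge Chern class of $L$
by $c_1(L)\in H^1(X,\Omega^1_X)$. The following lemma is a version of the
calculation for $B\mu_p$ in \cite{ABM}.

\begin{Lemma}\label{lem:torsion}
\begin{itemize}
\item[a)] The class $c_1(L)^q\in H^q(X,\Omega_X^q)$ maps to zero in
$H^0(X,\tau^{\ge-q}\cO_W)$. Consequently it is zero on the $E_{q+1}$-page,
and if $c_1(L)^q\ne0$ then $\eps_q\ne0$.
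\item[b)] We have $d_r(\omega_L)=0$ for all $r<q$.
\end{itemize}
\end{Lemma}

\begin{proof}
Represent $\cO_W$ by the sheafified Hochschild complex $\cC$, the simplicial
ring with terms $\cC_m=\cO_X^{\otimes_\bk(m+1)}$; see \cite{Swa}. Let $\cK$
be the kernel of the multiplication $\cC\to\cO_X$. Then $\cK/\cK^2$ is the
nerve of the sheaf of groups $\Omega^1_X$. Since $X$ is smooth,
$\cK^n/\cK^{n+1}=\Sym^n(\cK/\cK^2)\simeq\Omega_X^n[n]$. The cohomology of
$\cC$ is the exterior algebra on $H^{-1}(\cC)=\Omega^1_X$, so it follows that
$\cC/\cK^{n+1}\simeq\tau^{\ge-n}\cO_W$. Thus the HKR spectral sequence is
that of the $\cK$-adic filtration, and in particular it is multiplicative.

The Dennis trace is the homomorphism of simplicial sheaves of groups from
the nerve of $\cO_X^\times$ to $1+\cK/\cK^{n+1}$ given by
\[ (f_1,\dots,f_m)\mapsto(f_1\cdots f_m)^{-1}\otimes f_1\otimes\dots\otimes
f_m. \]
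For $n=1$ it represents $d\log:\cO_X^\times[1]\to\Omega_X^1[1]$. Recall that
for a simplicial abelian sheaf $G$ and $j\ge0$, the group $H^{-j}(X,G)$ is
$\pi_j$ of the space of derived sections of $G$. This space depends only on
the underlying simplicial sheaf of sets \cite{Bro}.

Take $n=q$. We get a homomorphism from $\Pic X$ to the units of the
commutative $\bk$-algebra $H^0(X,\cC/\cK^{q+1})$. It sends $L$ to $1+u$,
where $u\in H^0(X,\cK/\cK^{q+1})$ lifts $c_1(L)$. Since $L^q$ is trivial,
$u^q=(1+u)^q-1=0$. But $u^q$ is the image of
$c_1(L)^q\in H^0(X,\cK^q/\cK^{q+1})$. This proves the first assertion of a).
It implies that $c_1(L)^q$ is a boundary, and no $d_r$ with $r>q$ can reach
$H^q(X,\Omega_X^q)$. Finally, if $\eps_q=0$ then
$H^q(X,\Omega^q_X)\to H^0(X,\tau^{\ge-q}\cO_W)$ is injective.

Now take $n=q-1$. Because $(1+x)^q=1+x^q$, the group $G=1+\cK/\cK^q$ is a
simplicial sheaf of $\bZ/q$-modules. In the derived category of abelian
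sheaves the Dennis trace $\cO_X^\times[1]\to G$ therefore factors through
\[ \cO_X^\times\otimes^L\bZ/q\,[1]=(\cO_X^\times/\cO_X^{\times q})[1], \]
the equality holding because $\cO_X^\times$ has no $p$-torsion. So $f$ gives
a class in $H^{-1}(X,G)$. As pointed simplicial sheaves $G$ and $\cK/\cK^q$
are isomorphic, and we obtain a class in $H^{-1}(X,\cK/\cK^q)$. Its image in
$H^0(X,\Omega_X^1)$ can be computed locally, and equals $df/f$. This
proves b).
\end{proof}

\para\textbf{The toric example.}
We prove Theorem~\ref{thm:toric}. Write $\cV=\cO\oplus\cO(q)$ and
$\pi:T=\bP(\cV)\to\bP^q$. Let $U\subset T$ be the complement of the two
sections given by the summands of $\cV$. It is the $\Gm$-torsor of $\cO(q)$,
so the line bundle $L=\pi^*\cO(1)|_U$ has trivial $q$-th power.

Over the standard charts of $\bP^q$ the fiber coordinates $t$ on $U$ differ
by $q$-th powers of units. The forms $dt/t$ therefore glue, and they split
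$\Omega^1_U$ as $\pi^*\Omega^1_{\bP^q}\oplus\cO_U$. Moreover $U$ is affine
over $\bP^q$, and the direct image of $\cO_U$ is
$\bigoplus_{m\in\bZ}\cO(qm)$. It follows that the pullback
\[ H^q(\bP^q,\Omega^q_{\bP^q})\to H^q(U,\Omega^q_U) \]
is split injective. Hence $c_1(L)^q\neq0$. By Lemma~\ref{lem:torsion} the
class $\eps_q$ of the diagonal of $T$ is non-zero, because its restriction
to $U$ is non-zero.

The second embedding is
\[ i':T\hookrightarrow Y'=(T\times_{\bP^q}T)\times\bP^q,\qquad
x\mapsto(x,x,\pi(x)). \]
The diagonal of $T\times_{\bP^q}T$ is a divisor, and the diagonal of
$\bP^q\times\bP^q$ is the zero scheme of Beilinson's section of
$\cO(1)\boxtimes T_{\bP^q}(-1)$. So $i'(T)$, which has codimension $q+1$, is
the zero scheme of a section of a bundle of rank $q+1$. The Koszul complex
of this section restricts to $T$ with zero differential. By
Proposition~\ref{prop:converse} the embedding $i'$ satisfies all the
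conditions $(*_n)$, and its self-intersection fibers over $T$.

Both $T\times T$ and $Y'$ are $\bP^1$-bundles over $T\times\bP^q$. They are
the projectivizations of the pullbacks of $\mathrm{pr}_2^*\cV$ and
$\mathrm{pr}_1^*\cV$ from $\bP^q\times\bP^q$. Let $\Delta^{(q-1)}$ be the
$(q-1)$-st neighborhood of the diagonal of $\bP^q$. On it
$\mathrm{pr}_1^*h^q=\mathrm{pr}_2^*h^q$ for every local function $h$. The
transition functions of $\cV$ are $q$-th powers, so $\mathrm{pr}_1^*\cV$ and
$\mathrm{pr}_2^*\cV$ are isomorphic on $\Delta^{(q-1)}$, by a map which is
the identity on the diagonal. Thus $T\times T$ and $Y'$ are isomorphic over
$\Delta^{(q-1)}$, compatibly with the embeddings of $T$. The two $(q-1)$-st
neighborhoods of $T$ lie over $\Delta^{(q-1)}$, so they are isomorphic.

By Proposition~\ref{prop:nbhd} the diagonal of $T$ satisfies $(*_n)$ for
$n<q$. It satisfies $(*)$ and $(*_{q+1})$ by (\ref{par:diag}), and the
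conditions with $n>q+1$ are vacuous. \qed

\medskip
Multiplying both ambient varieties by a projective space, and placing $T$
over a rational point of it, replaces each $\cO_W$ by a direct sum of its
shifts. This gives such pairs of embeddings in every codimension $c>q$.

\para\label{par:field}\textbf{The projective example.}
In the previous example the torsion line bundle exists only on an open set.
For Theorem~\ref{thm:ss} we need one on a projective variety. We start from
a $\mu_q$-torsor on an open rational variety, and absorb its ramification in
a deeper cover, twisted by an elliptic curve.

Assume that $\bk$ is algebraically closed. Fix $n\ge2$, which will
eventually be $q$, and put $M=q^{n+1}$. In the rational function field
$\bk(t,z_2,\dots,z_n)$ set $z_1=1$ and
\[ s_j=z_j^q/t\quad(1\le j\le n),\qquad
g=s_1^{q^n}\prod_{j=1}^n(s_j-1)^{q^{n-j}}. \]
Let $C$ be an ordinary elliptic curve. Choose a divisor $\Theta$ on $C$ whose
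class has order exactly $M$, and a function $\theta$ with
$\dv\theta=M\Theta$. Then $\theta$ is not a $p$-th power, so
$d\theta/\theta$ is a non-zero regular form on $C$. It vanishes nowhere,
because $C$ is elliptic. In particular $g\theta$ is not a $p$-th power, and
\[ K=\bk(C)(t,z_2,\dots,z_n)(w),\qquad w^M=g\theta, \]
is a field of degree $q^{n-1}M$ over $\bk(C)(s_1,\dots,s_n)$.

\begin{Lemma}\label{lem:model}
There is a smooth projective variety $X$ of dimension $n+1$ with function
field $K$, on which the rational maps $s_j:X\to\bP^1$ and $\pi:X\to C$ are
morphisms.
\end{Lemma}

\begin{proof}
We apply toroidal resolution twice \cite[Chapter II, Theorem $11^*$]{KKMS}.
It states, in any characteristic, that a toroidal embedding without
self-intersection has a projective resolution which is an isomorphism over
the open stratum and has simple normal crossings boundary.

Regard $M_{0,n+2}$ as the space of configurations
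$(0,\infty,z_1=1,z_2,\dots,z_n)$ on the $t$-line. The universal curve over
$\Mbar_{0,n+2}$ is $\Mbar_{0,n+3}$. At a node it has the local equation
$xy=\tau$, where $\tau$ is a coordinate on the base defining a boundary
component \cite{Knu}. Pull this family back by the $\bk$-linear $q$-power
Frobenius of the base. The marked points become $0,\infty,z_j^q$, and the
equations at the nodes become $xy=\tau^q$. The total space, with the marked
sections and the singular fibers as boundary, is thus toroidal without
self-intersection. Let $Z$ be a projective toroidal resolution of it. Each
$s_j$ is a cross-ratio, pulled back from a forgetful map
$\Mbar_{0,n+3}\to\Mbar_{0,4}$, and so is a morphism $Z\to\bP^1$. The
functions $s_j$ and $s_j-1$, and hence $g$, are units off the boundary
of $Z$.

Let $X_0$ be the normalization of $Z\times C$ in $K$. The map
$X_0\to Z\times C$ is finite and purely inseparable, hence a homeomorphism.
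Near a closed point of $Z\times C$ choose coordinates $\tau_1,\dots,\tau_n$
on $Z$ in which the boundary is $\tau_1\cdots\tau_m=0$. Write
\[ g=\tau_1^{a_1}\cdots\tau_m^{a_m}g_0,\qquad\theta=h^M\theta_0, \]
with $g_0$ a local unit on $Z$ and $\theta_0$ a local unit on $C$. Put
$\eta=g_0\theta_0$. The form $d\theta_0/\theta_0=d\theta/\theta$ has no
zeros, so $(\tau_1,\dots,\tau_n,\eta)$ is an \'etale map to
$\bA^n\times\Gm$ near our point. With $w'=w/h$, the equation of $K$ reads
\[ (w')^M=\tau_1^{a_1}\cdots\tau_m^{a_m}\eta. \]
The normalization of $\bA^n\times\Gm$ in this monomial extension is the
product of $\bA^{n-m}$ with a toric variety, whose torus has coordinates
$\tau_1,\dots,\tau_m,w'$. Normalization commutes with \'etale base change,
so $X_0$ is toroidal. Its boundary components are locally \'etale over toric
divisors, hence normal, so it has no self-intersection. Let $X$ be a
projective toroidal resolution of $X_0$.
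\end{proof}

\begin{Lemma}\label{lem:divisible}
The divisors of the functions $s_j$ on $X$ are divisible by $q$.
\end{Lemma}

\begin{proof}
Let $v$ be the valuation of a prime divisor on $X$. Since $s_j/s_1=z_j^q$,
the integers $v(s_j)$ are congruent modulo $q$. Since $M$ divides
$v(\theta)$ and $v(g\theta)$, the number
\[ \frac{v(g)}M=\frac{v(s_1)}q+\sum_{j=1}^n\frac{v(s_j-1)}{q^{j+1}} \]
is an integer. Suppose that $q$ does not divide $v(s_1)$. Then the $v(s_j)$
are all non-zero and have the same $p$-adic valuation, which is smaller than
that of $q$. Also $v(s_j-1)=\min(0,v(s_j))$ is either $0$ or $v(s_j)$. So the
non-zero terms on the right, which include the first, have pairwise distinct
negative $p$-adic valuations. Their sum cannot be an integer.
\end{proof}

\para
Put $D_j=\frac1q\dv s_j$. As $D_j-D_1=\dv z_j$, these divisors all define
the same line bundle $L$, and $L^q\cong\cO_X$. We write $[L]$ for its class
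in the Chow ring of $X$.

\begin{Proposition}\label{prop:chow}
In $\CH_0(C)=\Pic C$ we have $\pi_*([L]^{n+1})=-(M/q)\,\Theta$.
\end{Proposition}

\begin{proof}
The divisors $s_j^*(0)$ and $s_j^*(\infty)$ are disjoint, so by
Lemma~\ref{lem:divisible} they can be written as $qD_j^0$ and $qD_j^\infty$.
Then $D_j=D_j^0-D_j^\infty$. For a subset $\Sigma\subset\{1,\dots,n\}$ let
$F_\Sigma\subset X$ be the locus where $s_j=\infty$ for $j\in\Sigma$ and
$s_j=0$ for $j\notin\Sigma$. Intersecting Cartier divisors with supports
\cite[Chapter 2]{Ful} gives classes
\[ \gamma_\Sigma=\prod_{j\in\Sigma}D_j^\infty\prod_{j\notin\Sigma}D_j^0
\in\CH_1(F_\Sigma),\qquad\text{with}\quad
[L]^n=\sum_\Sigma(-1)^{|\Sigma|}\gamma_\Sigma\ \text{ in }\CH_1(X). \]
On $X$ the class $q^n\gamma_\Sigma$ is the pullback of
$\{\mathrm{pt}\}\times C$ under the map $X\to(\bP^1)^n\times C$, which has
degree $q^{n-1}M$. By the projection formula,
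\[ \pi_*\gamma_\Sigma=(M/q)\,[C]. \]

Next we identify $L$ near $F_\Sigma$. In a neighborhood of $F_\Sigma$ the
divisor of $s_j-1$ is $qD_j$ for $j\in\Sigma$, and is zero for
$j\notin\Sigma$. In that neighborhood the equation $w^M=g\theta$ gives an
equality of $\mathbb Q$-divisors
\[ \dv w=D_1+\sum_{j\in\Sigma}q^{-j}D_j+\pi^*\Theta. \]
Let $m$ be the largest element of $\Sigma$, or $0$ if $\Sigma$ is empty, and
multiply this equality by $q^m$. All coefficients become integers. Among the
terms involving the $D_j$, exactly one has coefficient $1$, and the others
have coefficients divisible by $q$. Since $L^q$ is trivial, we find
\[ L|_{F_\Sigma}\cong\pi^*\cO_C(-q^m\Theta)|_{F_\Sigma}. \]
Therefore $\pi_*([L]\cdot\gamma_\Sigma)=-q^m(M/q)\,\Theta$. This is zero in
$\Pic C$ for $m\ge1$, so only $\Sigma=\emptyset$ contributes.
\end{proof}

\begin{Corollary}\label{cor:hodge}
Let $e$ be a non-zero element of $H^1(C,\cO_C)$. Then
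\[ c_1(L)^n\cup\omega_L\cup\pi^*e\ne0\quad\text{in }
H^{n+1}(X,\Omega_X^{n+1}). \]
\end{Corollary}

\begin{proof}
Write $L$ as a difference of very ample bundles and expand its $n$-th power.
By Bertini's theorem this expresses $[L]^n$ as an integer combination
$\sum m_\Gamma[\Gamma]$ of smooth connected complete intersection curves,
each finite over $C$. The same combination represents $c_1(L)^n$ in Hodge
cohomology. Denoting the trace maps of Serre duality by $\int$, we have, up
to an overall sign,
\[ \int_Xc_1(L)^n\cup\omega_L\cup\pi^*e
=\sum m_\Gamma\int_\Gamma\omega_{L|_\Gamma}\cup\pi^*e
=\sum m_\Gamma\int_C\operatorname{tr}_{\Gamma/C}(\omega_{L|_\Gamma})\cup e. \]
The trace on differentials satisfies
$\operatorname{tr}(df/f)=d(\Nm f)/\Nm f$. This is classical for separable
maps, and for the Frobenius map it is the fact that the Cartier operator
preserves logarithmic forms. Hence
$\operatorname{tr}_{\Gamma/C}(\omega_{L|_\Gamma})$ is the form attached to
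the $q$-torsion class $\pi_*([L]\cdot[\Gamma])\in\Pic C$. By additivity and
Proposition~\ref{prop:chow},
\[ \sum m_\Gamma\operatorname{tr}_{\Gamma/C}(\omega_{L|_\Gamma})
=-d\theta/\theta. \]
This form is non-zero, so its pairing with $e$ is non-zero by Serre duality
on $C$.
\end{proof}

\para
To finish the proof of Theorem~\ref{thm:ss} take $n=q$, so that $X$ has
dimension $q+1$. By Lemma~\ref{lem:torsion}\,a) the class $c_1(L)^q$ is zero
on the $E_{q+1}$-page. We claim that it is not zero on the $E_q$-page. The
classes $\omega_L$ and $\pi^*e$ are killed by $d_r$ for all $r<q$, by
Lemma~\ref{lem:torsion}\,b) and (\ref{par:diag}). If $c_1(L)^q$ vanished on
the $E_q$-page, then by multiplicativity so would
\[ c_1(L)^q\cup\omega_L\cup\pi^*e\in H^{q+1}(X,\Omega_X^{q+1}). \]
But this class is non-zero by Corollary~\ref{cor:hodge}, and by
(\ref{par:diag}) no non-zero differential reaches the group containing it.
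This proves the claim. Hence $c_1(L)^q$ is a non-zero element in the image of
\[ d_q:E_q^{0,-1}\longrightarrow E_q^{q,-q}, \]
and $d_q\ne0$. \qed

\end{document}
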